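# Large-data stability of Maxwellians for the hard-sphere Boltzmann equation: planar flows, thin tubes and the shock tube

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the hard-sphere Boltzmann equation with arbitrarily large data, which may contain vacuum and may have a polynomial velocity tail of any order $k>6$. For planar flows we prove a time-uniform pointwise bound and unconditional convergence to the Maxwellian, both on the whole line and, at an exponential rate, on the circle. We deduce global existence and convergence for large three-dimensional data in thin tubes. We also prove global well-posedness of the shock-tube problem between two arbitrary Maxwellians.

## 1. Introduction

### 1.1. Setting and results

We study
$$\mathsf Df:=\partial_tf+v\cdot\nabla_xf=Q(f,f):=Q^+(f,f)-\nu_ff,\tag{1.1}$$
$$Q^+(g,h)(v)=\iint|v-v_*|\,g(v')h(v_*')\,d\sigma\,dv_*,\qquad \nu_g(v)=\int|v-w|\,g(w)\,dw .$$
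Here $v\in\mathbb R^3$, $d\sigma$ is the uniform probability measure on $\mathbb S^2$, and $v',v_*'=\frac12(v+v_*\pm|v-v_*|\sigma)$. Throughout, $k>6$ is fixed and
$$\langle v\rangle=(1+|v|^2)^{1/2},\qquad \|g\|=\operatorname*{ess\,sup}\,\langle v\rangle^k|g|,\qquad \mu=(2\pi)^{-3/2}e^{-|v|^2/2}.$$
A *solution* is a function $f\ge0$, with $\|f(t)\|$ locally bounded in $t$, that satisfies (1.1) along almost every characteristic.

The spatial domain is the tube $\mathbb X=\Omega\times(\mathbb R/\varepsilon\mathbb Z)^2$. Either $\Omega=\mathbb R$, in which case we write $L=\infty$, or $\Omega=\mathbb R/L\mathbb Z$ with $1\le L<\infty$. In integrals over $\mathbb X$ the cross-section is given measure one. A function is *planar* if it does not depend on $x_2,x_3$. We then take $\varepsilon=1$ and write $x$ for $x_1$. Put
$$\Phi(f|M)=f\log(f/M)-f+M,\qquad H(f)=\int_{\mathbb X}\!\int\Phi(f|\mu)\,dv\,dx .$$

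A datum $f_0\ge0$ with $\|f_0\|<\infty$ is *admissible* if either

- $L=\infty$ and $H(f_0)<\infty$, or
- $L<\infty$ and $f_0$ has the same total mass, momentum and energy as $\mu$.

The first condition holds whenever $\langle v\rangle^2(f_0-\mu)$ is integrable. The second is a normalization, which any nonzero periodic datum satisfies after scaling and a Galilean transformation.

**Theorem A (planar flows).** *Let $f_0$ be planar and admissible, with $H(f_0)\le H_0$. There is a unique global solution, and it has the following properties.*

*(i) With $C,\lambda>0$ depending only on $k$ and $H_0$,*
$$\|f(t)\|\le C\big(1+e^{-\lambda t}\|f_0\|\big)\qquad(t\ge0).$$

*(ii) If $L=\infty$, then $\|f(t)-\mu\|\to0$ as $t\to\infty$, and $\int_0^\infty\|f(t)-\mu\|^4\,dt<\infty$.*

*(iii) If $L<\infty$, then with $C,\lambda>0$ depending only on $k$, $H_0$ and $L$,*
$$\|f(t)-\mu\|\le Ce^{-\lambda t}\|f_0-\mu\|\qquad(t\ge0).$$

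The exponent $4$ in (ii) is the one that holds for the heat equation on $\mathbb R$ with $L^2$ data.

**Theorem B (three-dimensional flows in thin tubes).** *For all $A,H_0>0$ there are $\varepsilon_0,B>0$, depending only on $k,A,H_0$, with the following property. Let $\varepsilon\le\varepsilon_0$, and let $F_0$ be any admissible datum on $\mathbb X$ with $\|F_0\|\le A$ and $H(F_0)\le H_0$. Then there is a unique global solution $F$, and $\sup_t\|F(t)\|\le B$. Conclusions (ii) and (iii) hold for $F$, with the constants in (iii) depending also on $A$ and $\varepsilon$.*

The datum $F_0$ need not be close in norm to a planar one. By reflection, Theorems A and B also cover slabs and thin square pipes with specular walls.

**Theorem C (shock tube).** *Let $\mu_-,\mu_+$ be Maxwellians with arbitrary positive densities, positive temperatures and bulk velocities. For planar $f\ge0$ on $\Omega=\mathbb R$ put*
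$$\Lambda(f)=1+\sqrt{\log(1+\|f\|)}+\iint_{x<0}\Phi(f|\mu_-)+\iint_{x>0}\Phi(f|\mu_+).$$
*If $\Lambda(f_0)<\infty$, there is a unique global solution, and $\Lambda(f(t))\le Ce^{Ct}\Lambda(f_0)$ with $C=C(k,\mu_\pm)$.*

In particular, the Riemann problem $f_0=\mu_-1_{x<0}+\mu_+1_{x>0}$ has a unique global solution for jumps of any strength.

### 1.2. Previous results

*Perturbative theory.* Stability of $\mu$ under small perturbations goes back to Ukai [22]. Polynomial tails were treated by Gualdani, Mischler and Mouhot [14] on the torus, and by Duan, Li and Liu [11] in the whole space. Large amplitudes are allowed when integral norms are small [10] or when the datum is nearly homogeneous [1]. The results on Riemann solutions containing shocks in [7, 20] concern waves of small strength.

*General large data.* Renormalized solutions exist globally [9], but without uniqueness or pointwise bounds. The convergence rates of Desvillettes and Villani [8] and of [14] are conditional on time-uniform bounds. So are the recent results of He, Jiang, Kim, Lee and Park [16].

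*Planar large data.* The interaction functional of Bony [3] and Cercignani [5] led to global strong solutions for truncated kernels, which exclude hard spheres [2, 21]. For such kernels, Wynter [21] also obtained bounds and decay for a finite mass of gas on the line.

The best result for hard spheres is the recent theorem of Zhu [23]. For planar data with $k>6$ and finite entropy relative to a single Maxwellian, Zhu proves global well-posedness and
$$\|f(t)\|\le\|f_0\|\,e^{C(1+t)}.$$

*What is new.* Theorem A replaces this exponential growth by a dissipative bound and determines the long-time behaviour. Part (ii) is a planar hard-sphere version of the stability theorem of [11] with no smallness assumption. It is the kinetic counterpart of Li and Liang's theorem for the one-dimensional compressible Navier–Stokes equations [17]. Theorem B leaves planar symmetry, in the spirit of Raugel and Sell [19]. Theorem C allows different states at the two ends of the line. To my knowledge all three theorems are new, except for the existence and uniqueness in Theorem A.

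We treat only hard spheres, and we do not address general three-dimensional domains or the long-time limit in Theorem C. The constant $C$ in A(iii) and the threshold $\varepsilon_0$ come from compactness arguments.

### 1.3. Method and credit

Three tools come from [23]: the gain–loss inequalities (2.3) and (2.5), the interaction argument of Lemma 6, and the flux identity behind Lemma 7. We reprove them in the form needed. The main new steps are these.

1. The flux identity also gives a *lower* bound on the collision frequency along almost every characteristic, even when vacuum is present (Lemma 9).
2. Only the part of $f$ above a high level can amplify $\|f\|$. Its flux is small on every time interval with small entropy production, and a bounded number of such intervals cover $[0,\infty)$.
3. On a unit time interval, $\log\|f\|$ is at most quadratic in the entropy (Proposition 8). This is exactly enough to control the entropy flux between two different temperatures.

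## 2. Preliminaries

Pointwise statements hold almost everywhere. We write $\int_s^t\nu$ for $\int_s^t\nu(\tau,x+\tau v,v)\,d\tau$, and likewise for other functions.

Let $d\mathsf m=|v-v_*|\,d\sigma\,dv_*\,dv$. This measure is invariant under the exchange of pre- and post-collisional velocities. The entropy production is
$$\mathcal D(t,x)=\frac14\int(ff_*-f'f_*')\log\frac{ff_*}{f'f_*'}\,d\mathsf m,\qquad d(t)=\int_{\mathbb X}\mathcal D\,dx .$$
Since $(a-b)^2\le\frac{a+b}2(a-b)\log\frac ab$, for any set $\mathcal S$ of collisions
$$\int_{\mathcal S}|ff_*-f'f_*'|\,d\mathsf m\le\Big(2\mathcal D\int_{\mathcal S}(ff_*+f'f_*')\,d\mathsf m\Big)^{1/2}.\tag{2.1}$$

### 2.1. The gain term

Define the flux
$$j_g(v)=\int|w_1-v_1|\,g(w)\,dw .$$
Fix $\eta\in(0,\frac12]$ and $\theta\in[\frac12,1)$ with $\frac4{k-2}(1-\eta)^{-k/2-2}\le\theta$. This is possible because $k>6$. For a given $v$, write
$$g_<(w)=g(w)1_{\langle w\rangle<\eta\langle v\rangle},\qquad g_>=g-g_< .$$
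For $g,h\ge0$ we have, at the point $v$,
$$Q^+(g_<,h_<)=0,\qquad\|g_>\|_\infty\le C\langle v\rangle^{-k}\|g\|,\qquad j_{g_>}\le\nu_{g_>}\le C\!\int\langle w\rangle g\,dw.\tag{2.2}$$
The first identity follows from conservation of energy.

**Lemma 1.** *For $g,h\ge0$,*
$$2\langle v\rangle^kQ^+(g_<,h)\le\theta\|h\|\,\nu_{g_<},\tag{2.3}$$
$$Q^+(g,h)\le2\big(\|g\|_\infty\|h\|_\infty\nu_g\nu_h\big)^{1/2},\tag{2.4}$$
$$Q^+(g,g)\le C\|g\|_\infty(\nu_gj_g)^{1/2}.\tag{2.5}$$
*For $f\ge0$ and $K\ge0$, put $f^K=(f-K\langle\cdot\rangle^{-k})_+$ and $j^K=j_{(f^K)_>}$. Then, with $C=C(k)$,*
$$\langle v\rangle^kQ^+(f,f)\le(\theta\|f\|+CK)\,\nu_f+C\|f\|\,j^K.\tag{2.6}$$

*Proof.* Carleman's representation is
$$Q^+(g,h)(v)=\frac1\pi\iint g(u)h(w)\,\delta\big((u-v)\cdot(w-v)\big)\,du\,dw.$$
In polar coordinates about $v$ it becomes
$$Q^+(g,h)=\frac1\pi\int_{\mathbb S^2}\int_{\mathbb S^2\cap\omega^\perp}I_g(\omega)I_h(e)\,de\,d\omega,\qquad I_g(\omega)=\int_0^\infty s\,g(v+s\omega)\,ds.\tag{2.7}$$
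Here $d\omega$ is area and $de$ is arc length. The measure $de\,d\omega$ is symmetric in $(\omega,e)$.

Suppose $\langle v+s\omega\rangle<\eta\langle v\rangle$ and $e\perp\omega$. Then $s\ge(1-\eta)\langle v\rangle$ and $|v\cdot e|\le\eta\langle v\rangle$, so $\langle v+re\rangle^2\ge(1-\eta)(\langle v\rangle^2+r^2)$. Hence
$$I_h(e)\le\frac{\|h\|\langle v\rangle^{2-k}}{(k-2)(1-\eta)^{k/2}}\le\frac\theta4\,\|h\|\langle v\rangle^{-k}s^2 .$$
Inserting this in (2.7) gives (2.3).

Let $R_g(\omega)=\int_0^\infty s^3g(v+s\omega)\,ds$, so that $\nu_g=\int R_g\,d\omega$ and $j_g=\int|\omega_1|R_g\,d\omega$. We have
$$I_g^2=2\int_0^\infty s\,g(v+s\omega)\int_0^sr\,g(v+r\omega)\,dr\,ds\le\|g\|_\infty R_g .$$
Cauchy–Schwarz in (2.7) now gives (2.4). If $g=h$, we may first restrict to $|e_1|\le|\omega_1|$ at the cost of a factor $2$. For fixed $\omega$ this set of $e$ has length at most $C|\omega_1|$, and Cauchy–Schwarz gives (2.5).

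Finally,
$$Q^+(f,f)\le2Q^+(f_<,f_>)+2Q^+\big((f-f^K)_>,f_>\big)+Q^+(f^K_>,f^K_>).$$
Since $\|f-f^K\|\le K$, this yields
$$\langle v\rangle^kQ^+(f,f)\le\theta\|f\|\nu_{f_<}+C(K\|f\|)^{1/2}\nu_{f_>}+C\|f\|(\nu_{f_>}j^K)^{1/2}.$$
Young's inequality gives (2.6). ∎

**Lemma 2.** *Let $f_n\ge0$ be defined for $t$ in an interval and $x\in\mathbb R^3$. Suppose $\|f_n(t)\|$ is uniformly bounded and $\mathsf Df_n$ is locally uniformly bounded. Then along a subsequence $f_n\rightharpoonup f$ weak-$*$, and for almost every $(t,x)$:*

- *$f_n(t,x,\cdot)\rightharpoonup f(t,x,\cdot)$ weak-$*$;*
- *$\nu_{f_n}\to\nu_f$ and $Q^+(f_n,f_n)\to Q^+(f,f)$, locally uniformly in $v$.*

*In particular $Q(f_n,f_n)\to Q(f,f)$ in distributions, so limits of solutions are solutions.*

*Proof.* By velocity averaging [13], $\int f_n\psi\,dv$ is compact in $L^2_{\rm loc}$ for each $\psi\in C_c(\mathbb R^3)$. A diagonal argument gives the first assertion and the convergence of $\nu_{f_n}$.

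The remaining assertion is a form of Lions' compactness of the gain term [18]. Fix a good $(t,x)$ and let $v_n\to v$. The functions $I_{f_n}$, centred at $v_n$, converge weakly in $L^2(\mathbb S^2)$ to $I_f$, centred at $v$. The great-circle transform in (2.7) is compact on $L^2(\mathbb S^2)$, because its eigenvalues $2\pi P_m(0)$ tend to zero ($P_m$ is the Legendre polynomial). Hence $Q^+(f_n,f_n)(v_n)\to Q^+(f,f)(v)$. ∎

### 2.2. Maximum principles

Let $f$ be a solution on $[t_0,t_1]$ and put $X=\sup_{[t_0,t_1]}\|f(t)\|$. Since $\int_{t_0}^t\nu_fe^{-\int_s^t\nu_f}ds\le1$, Duhamel's formula and (2.6) give
$$X\le\|f(t_0)\|+\theta X+CK+CX\operatorname*{ess\,sup}_{x,v}\int_{t_0}^{t_1}j^K.\tag{2.8}$$

We call a locally bounded function $\nu\ge0$ *damping* if there are $c_0,C_0>0$ such that, along almost every characteristic,
$$\int_s^t\nu\ge c_0(t-s)-C_0\qquad\text{for all }s<t.\tag{2.9}$$

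**Lemma 3.** *Let $\nu$ be damping on $[t_0,t_1]$ and let $0\le\vartheta<1$. There are $\delta_0,\lambda_0,C>0$, depending only on $c_0,C_0,\vartheta$, with the following property. Suppose that $\sup_t\|h(t)\|<\infty$ and*
$$\langle v\rangle^k|\mathsf Dh+\nu h|\le(\vartheta\nu+p)\|h(t)\|+(1+\nu)\,b(t),$$
*where $p,b\ge0$ and $\int_Jp\le\delta_0$ along characteristics for every interval $J\subset[t_0,t_1]$ of length at most one. Then for $0\le\lambda\le\lambda_0$,*
$$\|h(t)\|\le Ce^{-\lambda(t-t_0)}\|h(t_0)\|+C\sup_{t_0\le s\le t}e^{-\lambda(t-s)}b(s).$$

*Proof.* For $\lambda\le c_0/2$, the function $W(s)=\exp(\lambda(t-s)-\int_s^t\nu)$ is at most $e^{C_0-c_0(t-s)/2}$. Therefore
$$\int_{t_0}^t W\le C,\qquad\int_{t_0}^t Wp\le C\delta_0,\qquad\int_{t_0}^t W\nu=\int_{t_0}^t(W'+\lambda W)\le1+C\lambda.$$
By Duhamel's formula, $X(t)=\sup_{t_0\le s\le t}e^{\lambda s}\|h(s)\|$ satisfies
$$X(t)\le Ce^{\lambda t_0}\|h(t_0)\|+(\vartheta+C\lambda+C\delta_0)X(t)+C\sup_{s\le t}e^{\lambda s}b(s).$$
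The middle term is absorbed when $\lambda_0$ and $\delta_0$ are small. ∎

### 2.3. Local theory and entropy

**Lemma 4.** *Every $f_0\ge0$ on $\mathbb X$ with $\|f_0\|<\infty$ has a solution on $[0,c_*/\|f_0\|]$ with $\|f(t)\|\le C_*\|f_0\|$, where $c_*,C_*$ depend only on $k$. Solutions are unique. In particular, planar data give planar solutions.*

*Proof.* Let $\chi_n=1_{|v|\le n}$. The map $f\mapsto g$ defined by
$$\mathsf Dg+\chi_n\nu_fg=\chi_nQ^+(f,f),\qquad g(0)=f_0,$$
preserves nonnegativity and is a contraction for short times. This gives a solution $f_n$ of $\mathsf Df_n=\chi_nQ(f_n,f_n)$. Its norm is continuous in time, and it can be continued while that norm is finite.

Estimate (2.8) applies to $f_n$. With $K=0$ and (2.2) it reads $X\le\|f_0\|+\theta X+CtX^2$. This gives the asserted time and bound uniformly in $n$, and Lemma 2 lets us pass to the limit.

For uniqueness, let $h=f-\tilde f$ be the difference of two solutions with the same datum. The weak form of $Q$ and conservation of energy give the classical estimate
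$$\int\langle v\rangle^2\mathsf D|h|\,dv\le\int|h|\,(f+\tilde f)_*\langle v_*\rangle^2\,d\mathsf m\le C\int\langle v\rangle^2|h|\,dv .$$
Unfold $\Omega$ to $\mathbb R$ and put $y=\iint e^{-|x_1|/R}\langle v\rangle^2|h|$. Splitting the transport term at $|v|=R$ gives $y'\le Cy+CR^{6-k}$. Apply Gronwall's lemma and let $R\to\infty$. ∎

**Lemma 5.** *Let $\mathcal M=\exp\big((a+b\cdot v-|v|^2/2)/\Theta\big)$, where $a$, $b$ and $\Theta>0$ are smooth functions of $x_1$ with compactly supported derivatives. Put $\mathcal F(t)=\iint\Theta\,\Phi(f(t)|\mathcal M)$. If $f$ is a solution and $\mathcal F(0)<\infty$, then*
$$\mathcal F(t)+\int_0^t\!\!\int\Theta\mathcal D\le\mathcal F(0)+\int_0^t\mathcal R,$$
*where*
$$\mathcal R=\iint|v|\Big(|\Theta'||f\log f-f|+|a'+b'\cdot v|f+|\partial_1(\Theta\mathcal M)|\Big).$$

*Proof.* We have
$$\Theta\Phi=\Theta(f\log f-f)-(a+b\cdot v)f+\tfrac12|v|^2f+\Theta\mathcal M.$$
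Apply the local conservation laws and the local $H$-theorem. The latter is justified by using $f+\delta\langle v\rangle^{-k}$ in the entropy, which produces an error $O(\delta|\log\delta|)$, and then Fatou's lemma.

If $L=\infty$, first insert the weight $e^{-|x_1|/R}$ and call the weighted functional $\mathcal F_R$. Since $\Phi\le C\langle v\rangle^{2-k}$, splitting at $|v|=\sqrt R$ bounds the extra transport term by $R^{-1/2}\mathcal F_R+CR^{(6-k)/2}$. Apply Gronwall's lemma and let $R\to\infty$. ∎

Taking $\mathcal M=\mu$, we see that admissibility is preserved and that $H(f(t))+\int_s^td\le H(f(s))$ for $s<t$.

## 3. Planar estimates

In this section $f$ is a planar solution on $[0,T]$. We assume that, for a centred isotropic Gaussian $\Gamma(v)$ and some $E\ge1$,
$$\sup_t\iint_{f>\Gamma}f\,\big(\langle v\rangle^2+\log_+f\big)\le E,\qquad\int_0^Td(t)\,dt\le E.\tag{3.1}$$
Constants in this section depend only on $k$ and $\Gamma$, and not on $E$.

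Relative entropy controls the first quantity in (3.1). Indeed, if $\Gamma\ge e^{2+c|v|^2}\mathcal M$ with $c>0$, then on $\{f>\Gamma\}$
$$\Phi(f|\mathcal M)\ge\tfrac12f\log(f/\mathcal M)\ge c'f\big(\langle v\rangle^2+\log_+f\big).\tag{3.2}$$

Define
$$G=(f-\Gamma)_+,\qquad\mathcal A(t)=\int_\Omega\!\int GG_*\,d\mathsf m\,dx,\qquad\beta(t)=\big((E+\mathcal A(t))\,d(t)\big)^{1/2}.$$
Let $\chi(z)=(\frac12\operatorname{sgn}z-z)1_{|z|<1/2}$. Its derivative is the Dirac mass at $0$ minus $1_{|z|<1/2}$.

**Lemma 6.** *For every space interval $I$ of length one, $\int_I\int|Q(f,f)|\,dv\,dx\le C\beta(t)$. For every time interval $J$ of length at most one,*
$$\int_J\mathcal A\le CE^3,\qquad\int_J\beta\le CE^{3/2}\Big(\int_Jd\Big)^{1/2}.\tag{3.3}$$

*Proof.* Since $f\le G+\Gamma$ and $\Gamma'\Gamma'_*=\Gamma\Gamma_*$, we have $ff_*\le GG_*+R$ and $f'f'_*\le G'G'_*+R$, where
$$R=\Gamma\Gamma_*+G\Gamma_*+\Gamma G_*+G'\Gamma'_*+\Gamma'G'_* .$$
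Let $\mathcal S$ be the set of $(x,v,v_*,\sigma)$ with $f(x,v)>\Gamma(v)$. By (3.1), the integral of $R\,d\mathsf m\,dx$ over $\mathcal S$, or over $\{x\in I\}$, is at most $CE$. So (2.1) and Cauchy–Schwarz in $x$ give the first claim, and also
$$\int_{\mathcal S}|ff_*-f'f'_*|\,d\mathsf m\,dx\le C\beta.\tag{3.4}$$
Since $\mathsf DG=1_{f>\Gamma}Q(f,f)$, it follows that $\iint|\mathsf DG|\le C\beta$.

Put $\mathcal P=\iiint|v_1-w_1|G(x,v)G(x,w)\,dv\,dw\,dx$. We have $\int|\sigma_1|\,d\sigma=\frac12$ and $|v-v_*||\sigma_1|=|v_1'-v_{*1}'|$. Therefore (3.4) gives
$$\tfrac12\mathcal A\le\int_{\mathcal S}|\sigma_1|ff_*\,d\mathsf m\,dx\le C\beta+\int_{\mathcal S}|\sigma_1|f'f'_*\,d\mathsf m\,dx\le C\beta+\mathcal P+CE.$$

Now consider
$$\mathcal G(t)=\int_\Omega\int_{\mathbb R}\iint\chi(x-y)\operatorname{sgn}(v_1-w_1)\,G(x,v)G(y,w)\,dv\,dw\,dy\,dx,$$
which satisfies $|\mathcal G|\le E^2$. Differentiate in time, mollifying $\chi$ to justify the computation. The Dirac mass in $\chi'$ contributes $\mathcal P$. The rest of $\chi'$ contributes $O(E^2)$, and the terms containing $\mathsf DG$ contribute $O(E\beta)$. Hence
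$$\int_J\mathcal A\le CE^2+CE\int_J\beta\le CE^2+CE^{3/2}\Big(E+\int_J\mathcal A\Big)^{1/2}.$$
The left side is finite because $\mathcal A\le CE\|f\|$. This proves the first bound in (3.3), and Cauchy–Schwarz gives the second. ∎

**Lemma 7.** *Let $g$ be planar, with $0\le g\le f$ and $|\mathsf Dg|\le|Q(f,f)|$, and let $\ell\ge1$. For each $v$, almost every $x$, and all $s<t$,*
$$\Big|\int_s^tj_g-\frac1\ell\int_s^t\!\!\int_{|y-x-\tau v_1|<\ell/2}j_g(\tau,y,v)\,dy\,d\tau\Big|\le\sup_{\tau,\,|I|=\ell}\int_I\!\int g+C\ell\int_s^t\beta .$$

*Proof.* Differentiate in $\tau$ the quantity
$$\iint\chi\Big(\frac{y-x-\tau v_1}\ell\Big)\operatorname{sgn}(w_1-v_1)\,g(\tau,y,w)\,dw\,dy .$$
Transport produces the two integrands on the left. The term containing $\mathsf Dg$ is $O(\ell\beta)$ by Lemma 6. The endpoint values are bounded using $|\chi|\le\frac12$. ∎

Let $K\ge\max(\|\Gamma\|,e)$. Where $f^K(w)>0$, we have $f>\Gamma$ and $\log K\le k(\langle w\rangle^2+\log_+f)$. Therefore
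$$\iint\langle w\rangle f^K\,dw\,dx\le CE(\log K)^{-1/2}.\tag{3.5}$$
Apply Lemma 7 with $\ell=1$ and $g=(f^K)_>$, and use (2.2). For $|J|\le1$, along almost every characteristic,
$$\int_Jj^K\le CE(\log K)^{-1/2}+C\int_J\beta.\tag{3.6}$$

**Proposition 8.** *If (3.1) holds and $T\le1$, then $\sup_{t\le T}\|f(t)\|\le e^{CE^2}(1+\|f_0\|)$.*

*Proof.* Fix a small $\delta=\delta(k,\Gamma)$ and take $\log K=E^2/\delta^2$. By (3.3), $\int_0^T\beta\le CE^2$. So $[0,T]$ splits into at most $CE^2$ intervals $[t_i,t_{i+1}]$ with $\int_{t_i}^{t_{i+1}}\beta\le\delta$.

On each of these, (3.6) lets us absorb the last term of (2.8). This gives $\sup_{[t_i,t_{i+1}]}\|f\|\le C(\|f(t_i)\|+K)$. Iterating proves the claim. ∎

## 4. The shock tube: proof of Theorem C

The usual relative entropy with a variable temperature produces a third velocity moment, which we cannot control. Multiplying by the temperature, as in Lemma 5, replaces that moment by the entropy flux. This is the kinetic form of the ballistic free energy used in fluid mechanics [12].

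In this section constants depend only on $k$ and $\mu_\pm$. Put $\ell=\Lambda(f_0)$. Choose $a,b,\Theta$ as fixed smooth functions of $x/\ell$ such that $\mathcal M=\mu_\pm$ for $\pm x\ge\ell$. Choose $\Gamma$, independently of $\ell$, so that (3.2) holds.

For $|x|\le\ell$ we have $|\log(\mathcal M/\mu_\pm)|\le C\langle v\rangle^2$. By (3.2), for each $M\in\{\mathcal M,\mu_-,\mu_+\}$,
$$\int f\big(\langle v\rangle^2+\log_+f\big)\,dv\le C+C\int\Phi(f|M)\,dv .\tag{4.1}$$
Let $H_\pm(t)$ be the sum of the two integrals in $\Lambda(f(t))$. It follows that
$$\mathcal F\le C(H_\pm+\ell),\qquad H_\pm\le C(\mathcal F+\ell).\tag{4.2}$$

Set $Z(t)=\ell+\mathcal F(0)+\int_0^t\mathcal R$, so that $Z(0)\le C\ell$. Let $t\le1$ lie in the interval of existence. By Lemma 5, (3.1) holds on $[0,t]$ with $E=CZ(t)$. Since $\log(1+\|f_0\|)\le\ell^2\le Z^2$, Proposition 8 gives
$$\log(1+\|f(t)\|)\le CZ(t)^2.\tag{4.3}$$
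Consequently
$$|v|\log_+f\le CZ\,|v|(\log_+f)^{1/2}\le CZ\big(|v|^2+\log_+f\big).$$
For the negative part of the logarithm we use $-f\log f\le|v|f+e^{-|v|}$.

The derivatives of $a,b,\Theta$ are $O(1/\ell)$ and are supported in $|x|\le\ell$. Hence, by (4.1),
$$Z'=\mathcal R\le\frac{CZ}\ell\Big(\ell+\iint_{|x|\le\ell}f\big(\langle v\rangle^2+\log_+f\big)\Big)\le\frac{CZ^2}\ell .$$
Thus $Z/\ell$ stays bounded by a constant up to a time $T_0\in(0,1]$ that **does not depend on $\ell$**.

By (4.2), (4.3) and Lemma 4, the solution exists on $[0,T_0]$ and satisfies $\Lambda(f(t))\le C\Lambda(f_0)$ there. Restarting at $T_0,2T_0,\dots$, with a new $\ell$ each time, proves Theorem C. ∎

## 5. The uniform bound: proof of Theorem A(i)

Let $f$ be an admissible planar solution on $[0,T]$ with $H(f_0)\le H_0$. Constants now depend only on $k$ and $H_0$. By Lemma 5 and (3.2), condition (3.1) holds with $\Gamma=e^{2+|v|^2/4}\mu$ and $E\le C$.

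**Lemma 9.** *Along almost every characteristic, for all $s<t$,*
$$\int_s^t\nu_f\ge\int_s^tj_f\ge c\,\langle v_1\rangle(t-s)-C .$$

*Proof.* First we find $\ell=\ell(H_0)\ge1$ such that every interval $I$ of length $\ell$ carries mass at least $1$, at every time. We have $f\ge\mu/2-C\Phi(f|\mu)$ with an absolute constant $C$. Take $\ell=2+2CH_0$. If $\ell\le L$, the mass in $I$ is at least $\ell/2-CH_0=1$. If $\ell>L$, then $I$ contains a full period, whose mass is $L\ge1$.

Next, $\int_I\int\langle w\rangle^2f\le C$. So for a fixed large $R$, the mass in $I$ with $|w|>R$ is at most $\frac14$.

Since $f\le K\langle w\rangle^{-k}+f^K$, estimate (3.5) bounds the mass in $I$ with $|w_1-v_1|<\delta$ by $CK\delta+C(\log K)^{-1/2}$. This is at most $\frac14$ if we fix $K$ large and then $\delta$ small.

On the remaining mass, which is at least $\frac12$, we have $|w_1-v_1|\ge\max(\delta,|v_1|-R)$. Hence
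$$\frac1\ell\int_Ij_f(\tau,y,v)\,dy\ge2c\,\langle v_1\rangle .$$

Finally, by (3.3) and the bound on the total entropy production,
$$\int_s^t\beta\le\Big(\int_s^t(E+\mathcal A)\Big)^{1/2}H_0^{1/2}\le C\sqrt{1+t-s}.$$
Lemma 7 with $g=f$ gives $\int_s^tj_f\ge2c\langle v_1\rangle(t-s)-C\sqrt{1+t-s}$. Young's inequality finishes the proof. ∎

Thus $\nu_f$ is damping. By (2.6), $h=f$ satisfies the differential inequality of Lemma 3 with $\vartheta=\theta$, $p=Cj^K$ and $b=CK$. By (3.3) and (3.6), for $|J|\le1$,
$$\int_Jp\le C(\log K)^{-1/2}+C\Big(\int_Jd\Big)^{1/2}.$$
Fix $K$ so that the first term is at most $\delta_0/2$.

Since $\int_0^Td\le H_0$, we can split $[0,T]$ into at most $N(k,H_0)$ intervals $[t_i,t_{i+1}]$, possibly very long, with $C(\int_{t_i}^{t_{i+1}}d)^{1/2}\le\delta_0/2$. On each of them Lemma 3 gives
$$\|f(t)\|\le Ce^{-\lambda(t-t_i)}\|f(t_i)\|+CK.$$
Composing at most $N$ such estimates proves (i) on $[0,T]$, with constants independent of $T$ and $L$. By Lemma 4 the solution is global. ∎

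## 6. Thin tubes: global bounds

In this section and the next, functions on $\mathbb X$ are extended periodically to $\mathbb R^3$ when integrated over balls.

**Lemma 10.** *Given $B,T,\delta>0$, there is $\varepsilon_0>0$ with the following property. Let $F$ be a solution on a tube with $\varepsilon\le\varepsilon_0$. Let $f$ be the planar solution whose datum $f_0$ is the cross-sectional mean of $F_0$. Suppose $\|F\|,\|f\|\le B$ on $[0,T']$, where $T'\le T$. Then*
$$r=F-f-e^{-\int_0^t\nu_f}\,(F_0-f_0)(x-tv,v)$$
*satisfies $\int\langle v\rangle|r|\,dv\le\delta$ on $[0,T']\times\mathbb X$. Here $\nu_f$ is integrated along the characteristic through $(t,x,v)$.*

*Proof.* Since $\|r\|\le2B$, it suffices to make $\int_{|v|\le V}|r|\,dv$ small for a fixed $V$. We have $r(0)=0$ and
$$\mathsf Dr+\nu_fr=Q^+(F,F)-Q^+(f,f)-F(\nu_F-\nu_f).$$
Let
$$e(s,y)=\sup_{|v|\le V}\big(|Q^+(F,F)-Q^+(f,f)|+B|\nu_F-\nu_f|\big),$$
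which is bounded in terms of $B$ and $V$. In Duhamel's formula, substitute $y=x-(t-s)v$ when $t-s\ge\tau_0$. For every $\tau_0>0$ this gives
$$\int_{|v|\le V}|r(t,x,v)|\,dv\le C\tau_0+\tau_0^{-3}\int_0^{T'}\!\!\int_{|y-x|\le VT}e\,dy\,ds .$$

It remains to show that the last double integral tends to zero along any sequence $(F_n,f_n,x_n,T_n')$ with $\varepsilon_n\to0$. Translate so that $x_n=0$, and pass to a subsequence on which $T'_n$ converges. If the limit is zero there is nothing to prove. Otherwise apply Lemma 2 to $F_n$ and to $f_n$.

Both limits are planar solutions on $\mathbb R$, because $\varepsilon_n\to0$. They have the same datum, because $F_n(0)-f_n(0)\rightharpoonup0$. By Lemma 4 they coincide. Lemma 2 then gives $e_n\to0$ almost everywhere, and dominated convergence applies. ∎

**Proposition 11.** *Under the hypotheses of Theorem B, for $\varepsilon$ small, the solution $F$ is global and uniformly bounded, and $\nu_F$ is damping on $[0,\infty)$. All constants depend only on $k,A,H_0$.*

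*Proof.* Below, $c,\lambda,C,C_i$ depend only on $k$ and $H_0$, and $c$ is the constant of Lemma 9. We may assume $A$ is large.

The mean $f_0$ is admissible, with $\|f_0\|\le A$ and, by Jensen's inequality, $H(f_0)\le H_0$. Theorem A(i) and Lemma 9 give $\|f(t)\|\le2C_1A$ and
$$|F-f|\le C_1Ae^{-\lambda t}\langle v\rangle^{-k}+|r|,\qquad F\le C_1(1+Ae^{-\lambda t})\langle v\rangle^{-k}+|r|.\tag{6.1}$$
Choose $t_1$ so that $Ae^{-\lambda t_1}\le1$ and $C_1Ae^{-\lambda t_1}\int\langle w\rangle^{1-k}dw\le c/4$. Put $T=t_1+t_2$, where $t_2=t_2(k,H_0)$ is fixed below. Let $\delta\le c/4$ be small in terms of $T$, $k$ and $H_0$.

*Existence up to time $T$.* Suppose that $\int\langle v\rangle|r|\,dv\le\delta$ on $[0,T']$, with $T'\le T$. For $K=2C_1A$, (6.1) gives $F^K\le|r|$, so $j^K\le C\delta$ by (2.2). Since $\delta T$ is small, (2.8) yields $\|F\|\le C_2A$ on $[0,T']$. We may assume $C_2\ge2C_1$.

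Take $B=C_*C_2A$ and the corresponding $\varepsilon_0$ from Lemma 10. Whenever $\|F\|\le C_2A$ on $[0,T']$, Lemma 4 extends the solution by a fixed time with norm at most $B$. Lemma 10 and the previous paragraph restore the bound $C_2A$ on the longer interval. After finitely many steps we reach $T$.

*Return to the initial ball.* On $[t_1,T]$, (6.1) gives $\int\langle w\rangle|F-f|\,dw\le c/2$. Since $|w_1-v_1|\le\langle w\rangle\langle v_1\rangle$,
$$\nu_F\ge j_F\ge j_f-\tfrac c2\langle v_1\rangle .$$
By Lemma 9, $\nu_F$ is damping on $[t_1,T]$, with constants independent of $A$.

On the same interval $F^K\le|r|$ for $K=2C_1$. So (2.6) and Lemma 3 give
$$\|F(T)\|\le Ce^{-\lambda_0t_2}C_2A+C_3 .$$
We may assume $A\ge2C_3$. Fix $t_2$ so large that $\|F(T)\|\le A$ and $\int_{t_1}^T\nu_F\ge1$ along almost every characteristic.

Now $F(T)$ satisfies the same hypotheses as $F_0$. Iteration gives $\|F(t)\|\le B$ for all $t$, and (2.9) with $c_0=1/T$ and $C_0=2$. ∎

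## 7. Convergence to equilibrium

**Proposition 12.** *Let $f$ be a global admissible solution on any tube, with $H(f_0)\le H_0$ and $\sup_t\|f(t)\|\le B$. Suppose $\nu_f$ is damping, and put $h=f-\mu$.*

*(a) If $L=\infty$, then $\|h(t)\|\to0$ and $\int_0^\infty\|h(t)\|^4dt<\infty$.*

*(b) If $L<\infty$, then $\|h(t)\|\le Ce^{-\lambda t}\|h(0)\|$, with $C,\lambda>0$ depending only on $k,H_0,B,c_0,C_0,L,\varepsilon$.*

Together with Lemma 9, Theorem A(i) and Proposition 11, this proves Theorem A(ii) and Theorem B. It also proves A(iii) when $\|f_0\|\le2\|\mu\|+1$.

For larger data we have $\|f_0\|\le2\|f_0-\mu\|$. Then A(i) gives the estimate in A(iii) up to the time $t_1=\lambda^{-1}\log\|f_0\|$. After $t_1$ we have $\|f\|\le C(k,H_0)$, and (b) applies from $t_1$.

It remains to prove Proposition 12. Part (b) is close to the conditional theorems of [16]. We give a proof that covers all $k>6$ with uniform constants.

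### Step 1. From local integral norms to the supremum norm

Put
$$[h]_V=\sup_{x\in\mathbb R^3}\int_{|y-x|\le1}\int_{|w|\le V}|h|\,dw\,dy.$$
We claim that for some $V,\lambda,C>0$ and all $t\ge t_0\ge0$,
$$\|h(t)\|\le Ce^{-\lambda(t-t_0)}\|h(t_0)\|+C\int_{t_0}^te^{-\lambda(t-s)}[h(s)]_V\,ds.\tag{7.1}$$
The proof is a double Duhamel argument, as in [15].

We have $\mathsf Dh+\nu_fh=S$, where
$$\begin{aligned}S&=Q^+(h,f+\mu)-\mu\nu_h\\&=2Q^+(f_<,h_>)+2Q^+(h_<,\mu_>)+Q^+(h_>,f_>+\mu_>)-\mu\nu_h .\end{aligned}$$
Let $m(t,x)=\int\langle w\rangle|h|\,dw\le C\|h\|$. Use (2.2)–(2.4), together with $\|\mu_>\|\le C/\langle v\rangle$ and $\nu_{|h|}\le\langle v\rangle m$. The second and first forms of $S$ give, respectively,
$$\langle v\rangle^k|S|\le\theta\nu_f\|h\|+C(m\|h\|)^{1/2},\qquad|S|\le C\langle v\rangle(m\|h\|)^{1/2}.\tag{7.2}$$
Moreover, for each $\delta>0$ there are $V_\delta\geq1$ and $C_\delta$ such that
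$$(m\|h\|)^{1/2}\le\delta\|h\|+C_\delta\int_{|w|\le V_\delta}|h|\,dw.\tag{7.3}$$

Take $t_0=0$, a small $\lambda>0$, and $X(t)=\sup_{s\le t}e^{\lambda s}\|h(s)\|$. The first bound in (7.2), with (7.3) and Lemma 3, gives for some $V_1\ge1$
$$X(t)\le C\|h(0)\|+C\sup_{s\le t}e^{\lambda s}b(s),\qquad b(s)=\operatorname*{ess\,sup}_x\int_{|v|\le V_1}|h(s,x,v)|\,dv .$$
By Duhamel's formula and (2.9),
$$b(t)\le Ce^{-c_0t}\|h(0)\|+C\operatorname*{ess\,sup}_x\int_0^te^{-c_0\tau}\int_{|v|\le V_1}|S(t-\tau,x-\tau v,v)|\,dv\,d\tau .$$
Insert the second bound in (7.2). For $\tau\le\delta$ use $m\le C\|h\|$. For $\tau>\delta$ use (7.3) and substitute $y=x-\tau v$. The result is
$$e^{\lambda t}b(t)\le C\|h(0)\|+C\delta X(t)+C_\delta\int_0^te^{\lambda s}[h(s)]_{V_\delta}\,ds .$$
Taking $\delta$ small proves (7.1). From now on $V$ is fixed.

### Step 2. Qualitative convergence

**Claim.** *Let $f_n$ be admissible solutions on the given tube for $t\in[-n,n]$. Suppose $\|f_n\|\le B$, $H(f_n)\le H_0$, and the total entropy production of $f_n$ tends to zero. Then $f_n(0)\to\mu$ in $L^1_{\rm loc}$.*

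Take a subsequence and a limit $\bar f$ from Lemma 2. We may assume $\mathcal D(f_n)\to0$ almost everywhere. By (2.1), $\int|Q(f_n,f_n)|\,dv\to0$ almost everywhere, so $\mathsf D\bar f=0$.

For almost every $(t,x)$, the functions $f_n\nu_{f_n}=Q^+(f_n,f_n)-Q(f_n,f_n)$ converge strongly in $L^1_{\rm loc}(dv)$. If $\bar f(t,x,\cdot)\ne0$, then $\nu_{\bar f}>0$, and so $f_n\to\bar f$ strongly. If $\bar f(t,x,\cdot)=0$, the same holds because $f_n\ge0$. Fatou's lemma gives $\mathcal D(\bar f)=0$. By the equality case of the $H$-theorem [6], $\bar f(t,x,\cdot)$ is a Maxwellian or zero.

Choose two times $t_1<t_2$ at which this holds for almost every $x$. Put
$$\Psi(x,y)=\bar f\Big(t_1,x,\frac{y-x}{t_2-t_1}\Big)=\bar f\Big(t_2,y,\frac{y-x}{t_2-t_1}\Big).$$
The indicator of $\{\Psi>0\}$ depends on $x$ alone and also on $y$ alone, so it is constant. If $\Psi>0$, then $\log\Psi$ is a quadratic polynomial in each of $x$ and $y$ separately. By interpolation at generic points it is a polynomial.

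Thus either $\bar f=0$, or $\log\bar f=a+b\cdot v+c|v|^2$ with coefficients polynomial in $(t,x)$. By periodicity these do not depend on $x_2,x_3$. The equation $\mathsf D\log\bar f=0$ gives
$$\partial_1c=\partial_tc=0,\qquad\partial_1b=0,\qquad\partial_tb=-(\partial_1a)e_1,\qquad\partial_ta=0 .$$
So $\partial_1a$ is constant, and it vanishes because $\bar f$ is bounded.

In every case $\bar f$ is independent of $(t,x)$. If $L=\infty$, finiteness of the entropy forces $\bar f=\mu$. If $L<\infty$, the conservation laws do. Since $\mathsf Df_n$ is uniformly bounded, the convergence in $L^1_{\rm loc}(dt\,dx\,dv)$ also holds at the fixed time $0$. This proves the claim.

If $L=\infty$, apply the claim to space-time translates of $f$. It gives $[h(t)]_V\to0$, and (7.1) gives $\|h(t)\|\to0$.

If $L<\infty$, the convergence is uniform over all solutions satisfying the hypotheses with the same constants. Indeed, take any sequence $f_n$ of such solutions. The interval $[0,2n^2]$ contains a subinterval of length $2n$ on which $f_n$ produces entropy at most $H_0/n$. By the claim and dominated convergence, $H(f_n)$ at the midpoint tends to zero. By monotonicity $H(f_n(2n^2))\to0$.

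Pinsker's inequality gives $[h]_V\le CH(f)^{1/2}$. So (7.1) provides, for each $\delta>0$, a uniform time $T_\delta$ such that
$$\|h(t)\|\le\delta\qquad(t\ge T_\delta).\tag{7.4}$$

### Step 3. The exponential rate for $L<\infty$

By (7.1) and Gronwall's lemma, $\|h(t)\|\le Ce^{Ct}\|h(0)\|$. It therefore suffices to prove (b) starting from $T_\delta$, which we relabel as time $0$. We use Caflisch's decomposition [4] in the form given in [11].

Write $\mathsf Dh+\nu_\mu h=\mathcal Kh+Q(h,h)$, where $\mathcal Kg=2Q^+(\mu,g)-\mu\nu_g$. As in (7.2),
$$\langle v\rangle^k|\mathcal Kg|\le(\theta\nu_\mu+C)\|g\|,\qquad\langle v\rangle^k|Q(h,h)|\le C\nu_\mu\|h\|^2.\tag{7.5}$$
Since $\nu_\mu\ge c\langle v\rangle$, there is $R$ such that $\theta\nu_\mu+C\le\frac{1+\theta}2\nu_\mu$ for $|v|>R$. By contraction, there is a solution $h_1$ of
$$\mathsf Dh_1+\nu_\mu h_1=1_{|v|>R}\,\mathcal Kh_1+Q(h,h),\qquad h_1(0)=h(0).$$

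Let $\lambda'>0$ be small, and put
$$X(t)=\sup_{s\le t}e^{\lambda's}\|h(s)\|,\qquad N(t)=\|h(0)\|+\delta X(t).$$
Lemma 3 and (7.4) give $\|h_1(t)\|\le Ce^{-\lambda't}N(t)$.

Let $U(t)$ be the semigroup of the linearized equation $\mathsf Dg+\nu_\mu g=\mathcal Kg$. Let $\Pi$ be the projection onto its five-dimensional stationary space, which is determined by total mass, momentum and energy. We use two classical facts.

- The operator $\mathcal K$ is bounded for the norm $\|\mu^{-1/2}g\|$ (Grad; see [6]).
- On a periodic box, $U(t)(1-\Pi)$ has norm at most $Ce^{-\lambda_1t}$ on $L^2(\mu^{-1}dx\,dv)$, for some $\lambda_1>0$ ([22]; see also [14]).

The function $h_2=h-h_1$ solves the linearized equation with zero datum and source $1_{|v|\le R}\mathcal Kh_1$. By (7.5) and Duhamel's formula, this problem has at most one solution with locally bounded norm $\|\cdot\|$. By the first fact, that solution is
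$$h_2(t)=\int_0^tU(t-s)\,1_{|v|\le R}\,\mathcal Kh_1(s)\,ds .$$
Also $\Pi h_2=-\Pi h_1$, because $\Pi h=0$. For $\lambda'<\lambda_1$, the second fact gives $[h(t)]_V\le Ce^{-\lambda't}N(t)$.

Insert this in (7.1), with $\lambda'<\lambda$. We get $X(t)\le C\|h(0)\|+C\delta X(t)$, where $C$ does not depend on $\delta$. Taking $\delta$ small proves (b).

### Step 4. The $L^4$ estimate for $L=\infty$

Let $\mathbb B=\{|v|\le V\}$ and $\mathcal N=\operatorname{span}\{1,v_1,v_2,v_3,|v|^2\}$. Let $P$ be the orthogonal projection of $L^2(\mathbb B)$ onto $\mathcal N$, and write $|\cdot|_{\mathbb B}$ for the norm of $L^2(\mathbb B)$.

By Step 2, we can choose $t_0$ so that for $t\ge t_0$ the norm $\|h(t)\|$ is small and $\mu/2\le f\le2\mu$ on $\mathbb B$. Put $\phi=\log(f/\mu)$ on $\mathbb B$. We claim that
$$\int_{\mathbb X}|\phi|_{\mathbb B}^2\,dx\le CH_0,\qquad|\mathsf D\phi|_{\mathbb B}^2+|(1-P)\phi|_{\mathbb B}^2\le C\mathcal D.\tag{7.6}$$
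The first bound holds because $\Phi(f|\mu)\ge c\phi^2$ on $\mathbb B$. The bound on $\mathsf D\phi=Q(f,f)/f$ follows from the proof of (2.1), carried out at fixed $v$.

For the last term, fix $(t,x)$. Let $M$ minimize $\int(\sqrt f-\sqrt M)^2dv$ among Maxwellians whose parameters lie in a fixed small closed ball around those of $\mu$. As $\|h\|$ is small, the minimizer is interior. Hence $\sqrt f=\sqrt M(1+u)$, where $u\perp\mathcal N$ in $L^2(M\,dv)$ and $\int Mu^2$ is small.

Since $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$,
$$\mathcal D\ge\int MM_*\big(u+u_*-u'-u'_*+uu_*-u'u'_*\big)^2\,d\mathsf m .$$
The classical hard-sphere coercivity estimate [6] states that, for $u\perp\mathcal N$,
$$\int MM_*(u+u_*-u'-u_*')^2\,d\mathsf m\ge c\int\langle v\rangle Mu^2\,dv .$$
The quadratic terms are absorbed, because
$$\int MM_*u^2u_*^2\,d\mathsf m\le2\int Mu^2\int\langle v\rangle Mu^2.$$
So $\int Mu^2\le C\mathcal D$. On $\mathbb B$ we have $|\log f-\log M|\le C|u|$, and $\log(M/\mu)\in\mathcal N$. This proves (7.6).

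Next, for every unit vector $e$ and every $p\in L^2(\mathbb B)$,
$$|p|_{\mathbb B}^2\le C\int_0^1|(1-P)e^{-is\,e\cdot v}p|_{\mathbb B}^2\,ds.\tag{7.7}$$
Indeed, $\int_0^1e^{is\,e\cdot v}Pe^{-is\,e\cdot v}ds$ is a compact, nonnegative contraction. It does not have the eigenvalue $1$, since for $p\neq0$ the function $e^{-is\,e\cdot v}p$ cannot be a polynomial for every $s\in[0,1]$. Its norm is therefore less than $1$, and by rotation invariance it does not depend on $e$.

Take the Fourier transform in $x$, with frequency $\zeta\in\mathbb R\times(2\pi\varepsilon^{-1}\mathbb Z)^2$. Then $\partial_t\hat\phi+i\zeta\cdot v\,\hat\phi=\widehat{\mathsf D\phi}$. For $\zeta\ne0$, Duhamel's formula and (7.7) give
$$|\hat\phi(t)|_{\mathbb B}^2\le C|\zeta|\int_t^{t+1/|\zeta|}\Big(|(1-P)\hat\phi|_{\mathbb B}^2+|\zeta|^{-2}|\widehat{\mathsf D\phi}|_{\mathbb B}^2\Big)ds .$$
Multiply by $\min(1,|\zeta|^2)$ and integrate in $t$ and $\zeta$. By (7.6),
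$$\int_{t_0}^\infty Y(t)\,dt\le CH_0,\qquad\text{where }\ Y(t)=\int\min(1,|\zeta|^2)\,|\hat\phi(t,\zeta)|_{\mathbb B}^2\,d\zeta\le CH_0 .$$

The frequencies with $|\zeta|\le\rho:=\min(1,1/\varepsilon)$ form a one-dimensional interval. Splitting at $|\zeta|=Y^{1/2}$ and using Cauchy–Schwarz gives
$$\int_{|\zeta|\le\rho}|\hat\phi|_{\mathbb B}\,d\zeta\le CY^{1/4}.$$
This bounds the low-frequency part of $\phi$ in $L^\infty_xL^2(\mathbb B)$. The remaining part has $L^2$ norm at most $CY^{1/2}\le CY^{1/4}$.

Since $|h|\le C|\phi|$ on $\mathbb B$, we obtain $[h(t)]_V^4\le CY(t)$. Thus $[h]_V\in L^4(t_0,\infty)$. Young's convolution inequality in (7.1) gives $\|h\|\in L^4(0,\infty)$.

This completes the proofs of Proposition 12 and of Theorems A and B. ∎
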